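\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theo}{Theorem}
\newtheorem{Propo}{Proposition}
\newtheorem{lema}{Lemma}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\R}{\mathbb R}
\newcommand{\vep}{\varepsilon}
\newcommand{\pa}{\partial}

\title{Infinitely Many Sinks with Positive Probability in\\
Homoclinic and Heteroclinic Bifurcations on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study how often infinitely many sinks coexist when an area-contracting surface diffeomorphism unfolds a tangency. We consider generic one-parameter families of class $C^2$ in the parameter. For a homoclinic tangency of a weakly dissipative saddle, we prove that a set of parameters of positive Lebesgue measure displays infinitely many sinks in any prescribed neighbourhood of the closure of the orbit of tangency. This disproves, in the $C^2$ category, the conjecture of Tedeschini-Lalli--Yorke and Palis that this set has measure zero. For a heteroclinic cycle of the kind studied by Palis and Yoccoz, with a thick, weakly dissipative horseshoe, we prove that almost every parameter after the bifurcation displays infinitely many sinks. Here the diffeomorphisms themselves may be $C^\infty$. Both results come from tangencies whose unfolding vanishes to second order, which we produce by three successive passages through folds. The case of families that are $C^\infty$ in the parameter is not settled.
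\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The Context}
Newhouse \cite{N1,N2} discovered that near any dissipative homoclinic tangency on a surface there are open sets of diffeomorphisms whose generic element has infinitely many sinks. Robinson \cite{R} showed that, in a one-parameter unfolding, the corresponding parameters are residual in some intervals. A residual set may have Lebesgue measure zero, and it has long been expected that this one does.

The expectation goes back to Tedeschini-Lalli and Yorke \cite{TY}, and is part of the program of Palis on the finiteness of attractors \cite{PT2,P1}. We use the formulation of \cite[Conjecture~5]{P2}, as recalled in \cite{B1}. It asserts that when a generic one-parameter family of $C^2$ surface diffeomorphisms unfolds a homoclinic tangency, almost every parameter has only finitely many attractors in a small neighbourhood of the closure of the homoclinic orbit.

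Two kinds of results support it. First, sinks that make few turns along the homoclinic orbit are typically finite in number \cite{TY,GK}. Second, consider a first tangency associated with a horseshoe $K$. If $HD(K)<1$, most parameters after the bifurcation are hyperbolic \cite{PT1}. Palis and Yoccoz \cite{PY} treated heteroclinic cycles with $HD(K)$ somewhat larger than one, and proved that most parameters of a $C^\infty$ family give a non-uniformly hyperbolic horseshoe, with no attractors. They expected the same for all $HD(K)<2$.

In the opposite direction, Berger \cite{B1,B2} constructed locally generic families, of any finite regularity in the parameter, with infinitely many sinks at every parameter; see also \cite{BCP}. His construction rests on blenders, and so needs either a non-invertible map or dimension at least three. For surface diffeomorphisms, Berger and De Simoi \cite{BD} showed that the parameters with infinitely many sinks have Hausdorff dimension at least $1/2$. Mints and Turaev \cite{MT} obtained a dense, but not generic, set of families with infinitely many sinks on some interval.

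We show here that the conjecture above fails for generic $C^2$ families. We also show that the theorem of Palis and Yoccoz cannot be extended to all horseshoes if the dependence on the parameter is only $C^2$.

\subsection{The Setting and the Main Results}\label{setting}
Let $M$ be a closed surface and $2\le r\le\infty$. Denote by $\cF^r$ the space of families $(f_t)_{t\in[0,1]}$ of diffeomorphisms of $M$ whose derivatives $\pa_t^i\pa_z^jf_t(z)$ exist and are continuous for $i\le2$, $i+j\le r$, with the topology of uniform convergence of these derivatives. Thus $\cF^2$ is the space of $C^2$ families, and $\cF^\infty$ is the space of $C^2$ curves of $C^\infty$ diffeomorphisms. Each $\cF^r$ is a Baire space in which $C^\infty$ families are dense.

A horseshoe is {\it weakly dissipative} if, for some $n$, at each of its points
\[
\|Df^n|E^u\|^{-2}<\|Df^n|E^s\|<\|Df^n|E^u\|^{-1}.
\]
The {\it gaps} of a closed set in an arc are the components of its complement in that arc. The set is {\it $\tau$-thick} in the arc if any two gaps $G,G'$ are at distance at least $\tau\min(|G|,|G'|)$. A stable leaf $W^s(z)$ of a horseshoe is {\it inner} if the horseshoe accumulates at $z$ from both sides in $W^u_{\rm loc}(z)$. We fix
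\[
d=1-10^{-4}.
\]

Let $W\subset M$ be open. We denote by $\cN(W)$ the set of $C^2$ diffeomorphisms having a horseshoe $K\subset W$, and horseshoes $K^u,K^s\subset K$ (possibly equal to $K$), such that for some $m\in\mathbb N$, $L>100$ and $r_0>0$:

\medskip
{\bf (N1)} $K^u$ and $K^s$ are weakly dissipative;

{\bf (N2)} for $z\in K^u$ and $x\le r_0$, the arc of $W^s(z)$ of radius $x$ about $z$ contains at least $m^d+1$ points of $K^u$ at mutual distances at least $Lx/m$;

{\bf (N3)} for $z\in K^s$, the set $K^s$ is $Lm^2$-thick in the arc of $W^u(z)$ of radius $r_0$ about $z$;

{\bf (N4)} an unstable leaf of $K^u$ and an inner stable leaf of $K^s$ have a quadratic tangency whose orbit lies in $W$.

\medskip\noindent
This is Newhouse's classical configuration, with the added requirements that dissipation be weak and that the unstable lamination have transverse dimension close to one. The set $\cN(W)$ is open (Proposition~\ref{open}). By a sink in $W$ we mean a hyperbolic attracting periodic orbit contained in $W$.

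\medskip\noindent
{\bf Main Theorem.} {\it Let $2\le r\le\infty$. For a generic family in $\cF^r$, every open set $W$, and Lebesgue almost every $t$ such that $f_t\in\cN(W)$, the map $f_t$ has infinitely many sinks in $W$.}

\medskip
The first consequence concerns homoclinic bifurcations.

\begin{Theo}\label{homoclinic}
Let $2\le r<\infty$. A generic family in $\cF^r$ has the following property. Suppose that $f_{t_0}$ has a homoclinic tangency of a fixed saddle whose eigenvalues satisfy
\begin{equation}\label{saddle}
|\lambda_u|^{-10^{-5}/r}<|\lambda_s\lambda_u|<1 .
\end{equation}
Let $W$ be any neighbourhood of the closure of the orbit of tangency. Then the set of $t$ such that $f_t$ has infinitely many sinks in $W$ has positive Lebesgue measure in every neighbourhood of $t_0$.
\end{Theo}

Families that unfold such a tangency with non-zero speed form a non-empty open set. So the case $r=2$ disproves the conjecture.

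For the second consequence we recall the setting of \cite{PY}. A $C^\infty$ diffeomorphism $f$ has a horseshoe $K$ containing periodic points $p_s,p_u$ on distinct orbits. The manifolds $W^s(p_s)$ and $W^u(p_u)$ have a quadratic tangency at a point $q$, and the union of $K$ and the orbit of $q$ is the maximal invariant set in an open set $W$. In a small neighbourhood $\cU$ of $f$, the tangency persists on a hypersurface $\cU_0$. On one side $\cU_+$ of it, the two manifolds cross near $q$.

\begin{Theo}\label{heteroclinic}
There is an absolute constant $\tau_0$ with the following property. In the setting above, suppose that $K$ is weakly dissipative, and $\tau_0$-thick in all short arcs of its stable and unstable manifolds. Then $\cU_+\subset\cN(W)$ if $\cU$ is small. Hence, for a generic family in $\cF^\infty$ crossing $\cU_0$ transversally, $f_t$ has infinitely many sinks in $W$ for almost every $t$ with $f_t\in\cU_+$.
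\end{Theo}

For an example, map three evenly spaced vertical strips of the unit square, of width $\frac13-\epsilon$, affinely onto three evenly spaced horizontal strips of height $\frac13-2\epsilon$. Then create a first tangency between the two corner saddles, as in \cite[\S1.1]{PY}.

\medskip\noindent
{\bf Remark.} Our perturbations are small with all their derivatives in phase space, but they are not $C^3$-small in the parameter. We therefore say nothing about $C^\infty$ families, for which the question of Palis and Yoccoz remains open. Nor do we say anything about prevalent families, or about strongly dissipative saddles.

\subsection{A Summary of the Next Sections}
The general scheme is Berger's \cite{B1}. If a tangency unfolds degenerately to order two, a $C^2$-small perturbation makes it persist over an interval of parameters, and then produces a sink over that interval. The problem is to find such intervals around almost every parameter, without blenders.

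Section~2 is preparatory. It gives many well separated tangencies for each map, by a quantitative form of Newhouse's gap lemma (compare \cite{HKY}).

In Sections~3 and~4 we consider orbits that pass through three folds and are tangent at the middle one. The splitting function of such a tangency looks like
\[
\Gamma(t)\pm P\sqrt{|t-t_+|}\pm Q\sqrt{|t-t_-|},\qquad Q\ll P,
\]
where $\Gamma'\ne0$ and $P,Q$ are widths of strips of the horseshoe. When $|t-t_+|$ is of order $P^2$, the second term can cancel the first derivative. It creates a second derivative of order $P^{-2}$, which the third term can cancel. The use of repeated passages through folds to raise degeneracy goes back to \cite{GTS}. We need it with polynomial control of all scales.

Each such orbit requires coincidences between Cantor sets at scales far below the widths of its strips. As both dimensions are close to one, these coincidences have probability at least a small power of the scale, while the number of attempts is a larger negative power. Section~5 turns this into a statement about a definite proportion of the parameters. It uses a second moment estimate, in the spirit of Kaufman \cite{Kau} and C\'ordoba \cite{C}.

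Section~6 proves the Main Theorem, and Section~7 deduces Theorems~\ref{homoclinic} and~\ref{heteroclinic}.

\section{Intersections of Cantor Sets at a Tangency}
\subsection{The Splitting Function}\label{chart}
Let $f$ satisfy (N1)--(N3). These conditions persist in a $C^2$ neighbourhood of $f$, with the same $m$ and with uniform $L>100$ and $r_0$. For (N2) and (N3) this is the usual argument for the continuity of thickness \cite[Chapter~4]{PT2}. An iterate carries any small configuration of points or gaps to a fixed small scale $r_1$, with distortion $1+O(r_1)$, and at that scale the Cantor sets depend continuously on the map.

Let $q$ be a quadratic tangency between an unstable leaf of $K^u$ and a stable leaf of $K^s$, with orbit in $W$. Choose smooth coordinates $(w,v)$ centred at $q$ in which the common tangent is horizontal. A fixed number of iterates brings local stable leaves of $K^s$, and local unstable leaves of $K^u$, to graphs
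\[
v=s_a(w)\quad(a\in\cA),\qquad v=u_b(w)\quad(b\in\cB),\qquad |w|\le\ell,
\]
close to the two leaves through $q$. We label a leaf by its height at $w=0$, so that $\cA,\cB\subset\R$. When the map varies, leaves are followed by hyperbolic continuation. We take $\ell$ small, and then $\cA,\cB$ of much smaller diameter. We orient $v$ so that $s_a''-u_b''$ is positive and bounded away from zero.

The tangent fields of the two laminations extend to $C^1$ line fields, depending continuously on the map \cite[Appendix~1]{PT2}. Hence holonomies have distortion close to one at small scales, and near $0$ we have:

\medskip
{\bf (C1)} $\cA$ is $20m^2$-thick;

{\bf (C2)} if $E=\cA$ or $\cB$, an interval of radius $x$ centred at a point of $E$ contains at least $m^d+1$ points of $E$ at mutual distances at least $20x/m$.

\medskip\noindent
For $\cA$, (C2) follows from (C1): one half of the interval has no gap longer than $x/m^2$, and (N2) forces $m^d\le m/50$. Iterating (C2), we obtain:

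\medskip
{\bf (C3)} for $x'\le x$, such an interval contains at least $c(x/x')^d$ points of $E$ at mutual distances at least $x'$.

\medskip
Choose a smooth family of diffeomorphisms $\vartheta_{\xi,\zeta}$, supported in the chart, with $\vartheta_{0,0}=\mathrm{id}$ and
\begin{equation}\label{theta}
\vartheta_{\xi,\zeta}(w,v)=(w,(1+\zeta)v+\xi)\qquad\text{for }|w|,|v|\le2\ell .
\end{equation}
We take the chart disjoint from a neighbourhood of $K$ and of the rest of the orbit of $q$. For small $\ell$, forward iterates of the $s_a$ and backward iterates of the $u_b$ then avoid the chart and stay in $W$. Thus, for $\vartheta_{\xi,\zeta}\circ f$, the leaves $b$ and $a$ are tangent exactly when
\begin{equation}
\xi=\Gamma(b,a):=\min_w\bigl(s_a(w)-(1+\zeta)u_b(w)\bigr).
\end{equation}
If $\omega$ is the point of minimum, then $\pa_\zeta\Gamma=-u_b(\omega)$.

Write $\Delta$ for increments between two pairs of leaves. For small $\ell$ and $\zeta$,
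\begin{equation}\label{lip}
|\Delta\Gamma-\Delta a+\Delta b|,\quad|\Delta(\pa_\zeta\Gamma)+\Delta b|\ \le\ \tfrac1{100}(|\Delta a|+|\Delta b|).
\end{equation}
Indeed, the tangent fields are Lipschitz, so $\Delta s=(1+O(\ell))\Delta a$ and $\Delta u=(1+O(\ell))\Delta b$ at every $w$. This gives the first inequality. For the second, note also that $\Delta\omega=O(|\Delta a|+|\Delta b|)$ and $u_b'=O(\ell)$.

\subsection{Good Intervals}
Extend $\Gamma-a+b$ to $\R^2$ by McShane's formula. This preserves the first bound in (\ref{lip}), and the extension depends continuously on the map and on $\zeta$. The equation $\Gamma(b,a)=\xi$ then defines $b$ as an increasing function of $a$, with difference quotients in $[0.98,1.03]$. Let $\cA_\xi$ be the image of $\cA$ under this function. It is $4m^2$-thick near $0$, and its points move by at most $2|\Delta\xi|$ when $\xi$ varies. Tangencies correspond to points of $\cB\cap\cA_\xi$.

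\medskip\noindent
{\bf Definition.} An interval near $0$, of radius $x$ and centred at a point of $\cB$, is {\it good} if the gaps of $\cA_\xi$ in it have length at most $x/m$. It is {\it very good} if they have length at most $x/(2m)$.

\begin{lema}\label{gap}
A good interval of radius $x$ contains at least $m^d$ very good intervals of radius $x/m$, at mutual distances at least $x/m$. Consequently it contains a Cantor subset of $\cB\cap\cA_\xi$.
\end{lema}

\begin{proof}
Apply (C2) with radius $x/2$. We get at least $m^d+1$ subintervals of radius $x/m$, centred in $\cB$, at mutual distances at least $8x/m$. By thickness, at most one gap is longer than $x/(2m^2)$. It is not longer than $x/m$, so it meets at most one subinterval. The other subintervals are very good. Iterating gives the last assertion.
\end{proof}

\begin{Propo}\label{open}
Suppose that the stable leaf through $q$ is inner. For all maps close to $f$ and all small $\xi,\zeta$, there is a good interval of fixed radius, and there are uncountably many tangencies in the chart with an inner stable leaf. In particular, $\cN(W)$ is open.
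\end{Propo}

\begin{proof}
For $f$ itself and $\xi=\zeta=0$, the point $0$ belongs to $\cB$ and is accumulated by $\cA_0$ from both sides. Take a small $x_0$. If $[-x_0,x_0]$ is not very good, it has a gap longer than $x_0/(2m)$, at some distance $x>0$ from $0$. By thickness, every gap meeting $(-x,x)$ has length at most $x/(2m^2)$, so $[-x,x]$ is very good. In both cases we have a very good interval, and it remains good under small perturbations. Now apply Lemma~\ref{gap}, noting that only countably many leaves are not inner.
\end{proof}

\begin{Propo}\label{many}
In the setting of Proposition~\ref{open}, fix a map close to $f$ and small $\bar\xi,\zeta$. For every small $\rho$ there are numbers $\alpha_i$, $1\le i\le\rho^{-1/2}$, at mutual distances at least $\rho$, with the following property. For each $i$ and each $\xi$ with $|\xi-\bar\xi|\le\rho^2$, some pair $(b,a)\in\cB\times\cA$ satisfies
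\[
\Gamma(b,a)=\xi,\qquad|\pa_\zeta\Gamma(b,a)-\alpha_i|\le C\rho^2 .
\]
The constant $C$ and the threshold for $\rho$ are uniform.
\end{Propo}

\begin{proof}
Iterate Lemma~\ref{gap} at $\bar\xi$. We obtain $c\rho^{-d}\ge\rho^{-1/2}$ good intervals at mutual distances at least $10\rho$. Continuing, we find in each a very good interval $J_i$ with radius in $[10m\rho^2,10m^2\rho^2]$. When $\bar\xi$ is replaced by $\xi$, gaps grow by at most $4\rho^2$. So $J_i$ is still good and contains a tangency. Let $\alpha_i$ be the value of $\pa_\zeta\Gamma$ at one tangency in $J_i$ for $\bar\xi$. The estimates follow from (\ref{lip}).
\end{proof}

\section{Chains of Three Folds}
\subsection{The Perturbed Family}\label{family}
Let $(f_t)$ be a $C^\infty$ family. The {\it speed} of a tangency is $\pa_t\Gamma(b,a)$; it is continuous in $(b,a,t)$. We call $t_0$ {\it active} if $f_{t_0}$ satisfies (N1)--(N4) with a tangency of non-zero speed. By Proposition~\ref{open}, this is an open condition, and there are then three such tangencies $q_-,q_0,q_+$ on distinct orbits.

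Fix an active $t_0$. Take charts as in \ref{chart} at the three points, each disjoint from a neighbourhood of the other two orbits. We index their objects by $j\in\{-,0,+\}$. We may assume that $|\pa_t\Gamma_j|$ is bounded away from zero for all pairs of leaves, all $t$ near $t_0$ and all small $\zeta_j$.

Compose $f_t$ with the three maps (\ref{theta}), with parameters
\begin{equation}\label{pert}
(\xi_-+\beta(t-t_0),\zeta_-),\qquad(\xi_0,\zeta_0),\qquad(\xi_+,\zeta_+).
\end{equation}
Here $(\xi,\zeta,\beta)$ lies in a small neighbourhood of $0$ in $\R^3\times\R^3\times\R$.

Until Subsection~\ref{sinks} we fix $t_*$ near $t_0$. After a volume-preserving change of the parameter $\xi_-$, we write $\beta(t-t_*)$ in place of $\beta(t-t_0)$. Labels of leaves are measured at $t_*$. Constants $c,C$, and those implicit in $\asymp$ and $O(\cdot)$, depend only on the family and on the charts. We use the maximum norm.

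\subsection{Transitions}
Take a Markov partition for $K$ by small disjoint rectangles in $W$. An admissible word $V$ defines an affine-like iterate in the sense of \cite[\S3]{PY}. We denote the widths of its domain and of its image by $P(V)$ and $Q(V)$. A stable leaf in a chart has a future itinerary, and an unstable leaf has a past itinerary.

A {\it transition} from chart $j$ to chart $k$ is a word made of three parts: a long initial word of a leaf of $\cA_j$, a connecting word of bounded length, and a long final word of a leaf of $\cB_k$. Vertical lines in the charts are transverse to both laminations. Hence, for $|w|,|w'|\le\ell$, exactly one orbit segment of $f_t$ starts in chart $j$ at abscissa $w$, follows $V$, and arrives in chart $k$ at abscissa $w'$. We write its initial and final heights as
\[
v=A_V(w,w'),\qquad v'=B_V(w,w').
\]
It lies in $W$, and its intermediate points avoid the charts.

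\begin{lema}\label{standard}
{\rm(a)} The derivatives of any given order of $A_V,B_V,s_a,u_b$ in $(w,w',t)$ are bounded independently of $V,a,b$.

{\rm(b)} We have $|\pa_{w'}A_V|\asymp P(V)$. If $V$ and $a$ both begin with the word $V_1$, then $|A_V-s_a|\le CP(V_1)$. If $V_1$ is the longest common initial word of $a$ and $\tilde a$, then $|s_a-s_{\tilde a}|\asymp P(V_1)$. The symmetric statements hold for $\pa_wB_V$, $u_b$, final words and $Q$.

{\rm(c)} Widths are multiplicative under concatenation, up to a bounded factor. For a word of length $n$ they are exponentially small in $n$, and they change by a factor at most $Ce^{Cn|\Delta t|}$ when $t$ varies.
\end{lema}

\begin{proof}
Parts (b) and (c) are the usual bounded distortion estimates; see \cite[\S\S3.3, 3.4 and Proposition~16]{PY}. For (a), regard the orbit segment as the solution of a system of equations. There is one equation for each pair of consecutive points, taken from a finite list of smooth relations, and there are two boundary conditions $w,w'$. By the cone condition, the linearized system has an inverse whose supremum norm is bounded independently of the length. Differentiating the system repeatedly bounds all derivatives. Leaves are obtained as limits.
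\end{proof}

By (N1), there is $\theta\in(0,1]$ such that
\begin{equation}\label{diss}
cP(V)^2\le Q(V)\le CP(V)^{1+\theta}
\end{equation}
for the initial and final words above, and therefore for all transitions.

\subsection{Scales and a Convention}\label{scales}
All scales are powers of one small number $\rho$:
\begin{equation}
\begin{gathered}
\eta=\rho^\theta,\quad R=\rho^3,\quad\sigma_+=\rho^8,\quad\vep=\rho^{40},\quad\sigma_-=\rho^{140},\\
\nu=\sigma_-^2/\sigma_+^2=\rho^{264},\quad T=\rho^{300},\quad\delta_0=\rho^{319},\quad\delta=\rho^{603}.
\end{gathered}
\end{equation}
We restrict $t$ to $|t-t_*|\le1/|\log\rho|$. On this interval, the widths of words of length $O(|\log\rho|)$ vary by a bounded factor.

We say that a function is $O_*(x)$ if, for every $k\ge0$ and $\epsilon>0$, its derivatives of order $k$ are bounded by $C_{k,\epsilon}\,x\rho^{-\epsilon}$, uniformly in all choices. The variables always include $t,\zeta,\beta$. We use three rules, in which $x$ is a fixed positive power of $\rho$.

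\medskip
{\bf (O1)} The class $O_*(1)$ is stable under products, differentiation and composition, and under solving equations whose Jacobian has a bounded inverse. Changing such an equation by $O_*(x)$ changes its solution by $O_*(x)$.

{\bf (O2)} A function bounded by $Cx$, with uniformly bounded derivatives of all orders on a box with sides at least $1/|\log\rho|$, is $O_*(x)$. This is the interpolation inequality between $C^0$ and $C^k$, $k$ large. Thus the upper bounds in Lemma~\ref{standard}(b) hold in the $O_*$ sense.

{\bf (O3)} If $\delta\le|\tilde a-a|\le2R$, then $(s_{\tilde a}-s_a)/(\tilde a-a)=O_*(1)$ by (O2). Interpolating linearly between these two leaves makes the label one more variable, in which $s_a=O_*(1)$. The same holds for unstable leaves.

\medskip\noindent
Interpolated leaves have the same convexity and speed bounds as true ones. So when (O3) is applied to a label, a quantity shown to be $O_*(x)$ is Lipschitz in that label, with constant $C_\epsilon x\rho^{-\epsilon}$.

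\subsection{Cells and Chains}
A {\it cell} is a choice of a pair of leaves $(b_j,a_j)$ in each of the three charts, among those provided by Proposition~\ref{many}. Fix a cell.

Let $V$ be a transition from chart $0$ to chart $+$ that begins with a word of $a_0$ and ends with a word of $b_+$, both of $P$-width $\asymp\rho^4$. By (\ref{diss}),
\begin{equation}\label{V}
P(V)\asymp\sigma_+,\quad Q(V)\le\sigma_+\eta,\quad A_V=s_{a_0}+O_*(\rho^4),\quad B_V=u_{b_+}+O_*(\rho^4).
\end{equation}

Let $b\in\cB_0$ be within $R$ of $b_0$. Let $V'=V'(b)$ be a transition from chart $-$ to chart $0$ that begins with a word of $a_-$ of $P$-width $\asymp\vep$, and ends with a word of $b$ of such a length that $Q(V')\asymp\nu\sigma_-$. By (\ref{diss}), the first word has $Q$-width at least $c\vep^2$. So the last one has $Q$-width at most $C\rho^{324}\le\sigma_-^2\vep$. Hence
\begin{equation}\label{Vp}
\begin{gathered}
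Q(V')\asymp\nu\sigma_-,\qquad P(V')\le\sigma_-,\\
A_{V'}=s_{a_-}+O_*(\vep),\qquad B_{V'}=u_b+O_*(\sigma_-^2\vep).
\end{gathered}
\end{equation}

A {\it chain} of the cell is a quadruple $\gamma=(b',b,a,\kappa)$, where

-- $b'$ ranges over a $\delta$-separated subset of $\cB_-$ within $R$ of $b_-$;

-- $b$ ranges over a $\delta_0$-separated subset of $\cB_0$ within $R$ of $b_0$;

-- $a$ ranges over a $\delta$-separated subset of $\cA_+$ within $R$ of $a_+$;

-- $\sigma_+^2\kappa$ ranges over the multiples of $\delta$ in $[-\delta_0,\delta_0]$.

\noindent By (C3), we can choose these sets so that there are at least $c(R/\delta)^{3d}=c\rho^{0.18}(R/\delta)^3$ chains. In each cell we keep exactly
\begin{equation}\label{N}
N=\lceil\rho^{1/4}(R/\delta)^3\rceil
\end{equation}
of them.

Consider an orbit of the perturbed map that comes along the leaf $b'$, follows $V'$ and then $V$, and leaves along the leaf $a$. Its abscissae $w_-,w_0,w_+$ in the three charts satisfy
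\begin{equation}\label{chain}
\begin{aligned}
E_-&:=A_{V'}(w_-,w_0)-(1+\zeta_-)u_{b'}(w_-)-\beta(t-t_*)=\xi_-,\\
E_0&:=A_V(w_0,w_+)-(1+\zeta_0)B_{V'}(w_-,w_0)=\xi_0,\\
E_+&:=s_a(w_+)-(1+\zeta_+)B_V(w_0,w_+)=\xi_+ .
\end{aligned}
\end{equation}
A solution is a {\it tangency of the chain} if $\pa E_\pm/\pa w_\pm\ne0$ and if, once $w_\pm$ are eliminated by the two outer equations, $w_0$ is a non-degenerate critical point of $E_0$.

\medskip\noindent
{\bf Definition.} The parameter $(\xi,\zeta,\beta)$ is {\it $\rho$-flat} if there are a chain and a smooth function $\Phi$ on $[t_*-T,t_*+T]$ with the following properties. When $\xi_0$ is replaced by $\Phi(t)$, the chain has a tangency depending smoothly on $t$, and
\begin{equation}\label{flat}
|\pa_t^i(\Phi-\xi_0)|\le\rho^2\,T^{2-i},\qquad0\le i\le3 .
\end{equation}

\begin{Propo}\label{key}
For small $\rho$, each chain $\gamma$ determines a smooth map $\Xi_\gamma(\zeta,\beta)\in\R^3$ such that:

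{\rm(a)} $\Xi_\gamma=\bigl(\Gamma_-(b',a_-),\Gamma_0(b,a_0),\Gamma_+(b_+,a)\bigr)\big|_{t=t_*}+O_*(\rho^4)$;

{\rm(b)} if $|\xi-\Xi_\gamma(\zeta,\beta)|\le\delta$, then $(\xi,\zeta,\beta)$ is $\rho$-flat;

{\rm(c)} for every $\gamma$ and $\zeta$, with $\tilde\gamma$ ranging over the chains of the same cell,
\[
\int\#\{\tilde\gamma:|\Xi_{\tilde\gamma}(\zeta,\beta)-\Xi_\gamma(\zeta,\beta)|\le2\delta\}\,d\beta\le C|\log\rho| .
\]
\end{Propo}

\section{Proof of Proposition~\ref{key}}
Rule (O3) applies to the labels $a$ and $b'$ throughout this section. It applies to $b$ for the quantities marked with $\circ$, which do not involve $V'$.

\subsection{The Tangency Equation}
Write $w=w_0$. For fixed $w$, the function $E_\pm$ is uniformly convex in $w_\pm$. By the Morse lemma,
\[
E_\pm=G^\pm(w)+z_\pm^2,
\]
where $w_\pm$ is an $O_*(1)$ function of $(w,z_\pm)$ with $|\pa w_\pm/\pa z_\pm|\asymp1$. Let $D(w,z_+,z_-)$ be $E_0$ in these variables. Let $D^\circ(w,z_+)$ be the same expression with $B_{V'}$ replaced by $u_b$. From (\ref{V}) and (\ref{Vp}),
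\begin{align}
&D^\circ=s_{a_0}-(1+\zeta_0)u_b+O_*(\rho^4),&&D=D^\circ+O_*(\sigma_-^2\vep),\label{e1}\\
&D_{z_+}=\sigma_+\,e_+(w,z_+),&&D_{z_-}=\nu\sigma_-\,e_-(w,z_-),\label{e2}\\
&G^+=\Gamma_+(b_+,a)+O_*(\rho^4),&&G^+_w=O_*(\sigma_+\eta),\label{e3}\\
&G^-=\Gamma_-(b',a_-)-\beta(t-t_*)+O_*(\vep),&&G^-_w=O_*(\sigma_-).\label{e4}
\end{align}
Here $e_\pm=O_*(1)$ and $|e_\pm|\asymp1$. Of these functions, only $G^-$ depends on $\beta$.

Put $z_\pm=\sigma_\pm Z_\pm$, with $C_1^{-1}\le|Z_\pm|\le C_1$ for a large constant $C_1$. Both signs are allowed. Set
\[
\mu_+=\frac{D_{z_+}}{2z_+}=\frac{e_+}{2Z_+},\qquad\mu_-=\frac{D_{z_-}}{2z_-}=\frac{\nu e_-}{2Z_-}.
\]
The derivative of $D$ in $w$, with $E_\pm$ kept fixed, is
\[
\Theta=D_w-\mu_+G_w^+-\mu_-G_w^- .
\]
At fixed $Z=(Z_+,Z_-)$ we have $\Theta_w\asymp1$, so $\Theta=0$ determines $w$ as a function of $Z$.

This gives a tangency of the chain. Indeed, $\Theta_{Z_+}=O_*(\sigma_+\eta)$ and $\Theta_{Z_-}=O_*(\sigma_-^2\vep)$. With $E_\pm$ fixed, $dZ_+/dw=O_*(\eta/\sigma_+)$ and $dZ_-/dw=O_*(1/\sigma_-)$. So the total derivative of $\Theta$ is $D_{ww}+o(1)>0$.

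At this tangency, denote the values of $E_j$ by $H_j(Z)$; they also depend on $t,\zeta,\beta$. We shall check that the equations $H_\pm=\xi_\pm$ determine $Z$ locally. They then define $\Phi(t)=H_0$. Let
\[
X=\pa_t+\sigma_+^{-2}x_+\pa_{Z_+}+\sigma_-^{-2}x_-\pa_{Z_-}
\]
be the derivative in $t$ at fixed $\xi_\pm$, so that $x_\pm$ are defined by $XH_\pm=0$. Since $\Theta=0$, we have
\begin{equation}\label{F}
\Phi'=F_1:=D_t-\mu_+G_t^+-\mu_-G_t^-,\qquad\sigma_+^2\Phi''=F_2:=\sigma_+^2XF_1 .
\end{equation}

\subsection{Cancelling the First Derivative}
We first omit the passage through chart $-$, replacing $D$ by $D^\circ$ and $\mu_-$ by $0$. The resulting quantities are marked with $\circ$.

Let $\bar w$ be the point of minimum of $D^\circ(\cdot,0)$. Put $\bar e_\pm=e_\pm(\bar w,0)$ and
\[
g_-=\pa_t\Gamma_-(b',a_-)-\beta,\qquad g_0=\pa_t\Gamma_0(b,a_0),\qquad g_+=\pa_t\Gamma_+(b_+,a).
\]
These five quantities do not depend on $Z$, and they have modulus $\asymp1$.

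Since $\Theta^\circ=D_w^\circ(w,0)+O_*(\sigma_+\eta)$, we have $w^\circ=\bar w+O_*(\sigma_+\eta)$. From (\ref{e1})--(\ref{e3}),
\begin{equation}\label{H0}
\begin{aligned}
H_0^\circ&=D^\circ(\bar w,0)+\sigma_+^2\bigl(\bar e_+Z_++O_*(\eta)\bigr),\\
H_+^\circ&=G^+(\bar w)+\sigma_+^2\bigl(Z_+^2+O_*(\eta)\bigr).
\end{aligned}
\end{equation}
Hence $x_+^\circ=-g_+/(2Z_+)+O_*(\eta)$, and (\ref{F}) gives
\begin{equation}\label{F0}
F_1^\circ=g_0-\frac{\bar e_+g_+}{2Z_+}+O_*(\eta),\qquad F_2^\circ=-\frac{\bar e_+g_+^2}{4Z_+^3}+O_*(\eta).
\end{equation}

For $C_1$ large, $F_1^\circ$ has a unique zero $Z^\circ$, at which $|\pa_{Z_+}F_1^\circ|\asymp1$. At $Z_+=Z^\circ$ and $t=t_*$, define two vectors of $\R^2$:
\[
Y(b,a)=(H_0^\circ,H_+^\circ),\qquad
\mathbf c(b,a)=(c_0,c_+)=\frac{\pa_{Z_+}(H_0^\circ,H_+^\circ)}{\sigma_+^2\,\pa_{Z_+}F_1^\circ}.
\]
Then $\mathbf c=O_*(1)$ and $|c_0|\asymp|c_+|\asymp1$.

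\begin{lema}\label{Y}
Let $\mathbf c$ be any of these vectors. Suppose that two pairs $(b,a)$ in the cell satisfy $\Delta Y=y\,\mathbf c+O(\delta_0)$ for some $y\in\R$. Then
\[
|\Delta a|+|\Delta b|\le C(|y|+\delta_0),\qquad|y|\le C(|\Delta b|+\delta_0).
\]
\end{lema}

\begin{proof}
We have $Y=(\Gamma_0(b,a_0),\Gamma_+(b_+,a))+O_*(\rho^4)$. By (O3), the error is $\rho^3$-Lipschitz in $(b,a)$. So (\ref{lip}) shows that
\begin{equation}\label{bilip}
|\Delta Y|\asymp|\Delta a|+|\Delta b|,
\end{equation}
which gives the first inequality. The first component of $\Delta Y$ gives $|y|\le C(|\Delta b|+\rho^3|\Delta a|+\delta_0)$, and the second inequality follows.
\end{proof}

\subsection{Cancelling the Second Derivative}
We now restore the passage through chart $-$. By (\ref{e1}) and (\ref{e4}), $\Theta=\Theta^\circ+O_*(\sigma_-^2\vep)$. So $w=w^\circ+O_*(\sigma_-^2\vep)$, and
\begin{equation}\label{H}
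\begin{aligned}
H_j&=H_j^\circ+O_*(\sigma_-^2\vep)\qquad(j=0,+),\\
H_-&=G^-(w^\circ)+\sigma_-^2\bigl(Z_-^2+O_*(\vep)\bigr).
\end{aligned}
\end{equation}
The term $G^-(w^\circ)$ does not depend on $Z_-$, and its derivative in $Z_+$ is $O_*(\sigma_-)$. Therefore
\begin{equation}\label{jac}
\frac{\pa(H_+,H_-)}{\pa(\sigma_+^2Z_+,\sigma_-^2Z_-)}=\begin{pmatrix}2Z_+&0\\0&2Z_-\end{pmatrix}+o(1),
\end{equation}
which is the invertibility announced above. Solving $XH_\pm=0$ gives
\[
x_+=x_+^\circ+O_*(\vep),\qquad x_-=-\frac{g_-}{2Z_-}+O_*(\vep).
\]
Put $e=e_-(w^\circ,0)=\bar e_-+O_*(\eta)$. From (\ref{F}) and $\nu=\sigma_-^2/\sigma_+^2$ we obtain
\begin{equation}\label{F12}
F_1=F_1^\circ-\nu\Bigl(\frac{eg_-}{2Z_-}+O_*(\vep)\Bigr),\qquad F_2=F_2^\circ-\frac{eg_-^2}{4Z_-^3}+O_*(\vep).
\end{equation}

At $t=t_*$, consider the system
\begin{equation}\label{system}
F_1=\kappa,\qquad F_2=0,\qquad\text{where }|\kappa|\le\delta_0/\sigma_+^2=\rho^{303}.
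\end{equation}
Up to errors $O_*(\eta)$, it reads
\[
g_0-\frac{\bar e_+g_+}{2Z_+}=\kappa,\qquad\frac{\bar e_+g_+^2}{Z_+^3}+\frac{\bar e_-g_-^2}{Z_-^3}=0 .
\]
Whatever the signs of the coefficients, this last system has exactly one real solution. It is uniformly non-degenerate, and it lies well inside our range if $C_1$ is large. So (\ref{system}) has a solution $Z(\kappa,\zeta,\beta)=O_*(1)$. We define
\[
\Xi_\gamma=(\Xi_-,\Xi_0,\Xi_+):=(H_-,H_0,H_+)\bigl(Z(\kappa,\zeta,\beta)\bigr).
\]
Part (a) of the proposition follows from (\ref{e1}), (\ref{e3}) and (\ref{e4}).

To prove (b), let $|\xi-\Xi_\gamma|\le\delta$ and $|t-t_*|\le T$. By (\ref{jac}), the solution of $H_\pm=\xi_\pm$ continues to these values, and $Z$ moves by $O((\delta+|t-t_*|)/\sigma_-^2)=o(1)$. We have $\pa\Phi/\pa\xi_\pm=\mu_\pm=O(1)$, and the $Z$-derivatives of $F_1,F_2$ are bounded. So at $t_*$,
\[
|\Phi-\xi_0|\le C\delta,\qquad|\Phi'|\le|\kappa|+\frac{C\delta}{\sigma_-^2},\qquad|\Phi''|\le\frac{C\delta}{\sigma_-^2\sigma_+^2}.
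\]
These are at most $C\rho^3T^2$, $C\rho^3T$ and $C\rho^3$ respectively. On the whole interval,
\[
|\Phi'''|=\sigma_+^{-2}|XF_2|\le C\sigma_+^{-2}\sigma_-^{-2}=C\rho^4/T .
\]
Taylor's formula gives (\ref{flat}).

\subsection{Collisions Between Chains}
It remains to prove (c). The passage through chart $-$ shifts $\Xi_\gamma$ by an amount of order $\sigma_-^2$. This is much larger than the spacing $\delta_0$ of the labels $b$, and it may depend irregularly on $b$. The parameter $\beta$ was introduced to keep these shifts from creating clusters.

Let $h(b',b,a)$ be the value of $(e^2F_2^\circ/2)^{1/3}$ at $Z^\circ$ and $t_*$; all cube roots are real. Then $h=O_*(1)$, $|h|\asymp1$, and $h$ does not depend on $\beta$ or $\kappa$.

By (\ref{F12}), the solution of (\ref{system}) has $Z_+=Z^\circ+O(\nu)$. The second equation gives $eg_-/(2Z_-)=hg_-^{1/3}+O(\rho^{39})$. The first then gives
\[
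F_1^\circ(Z_+)=\kappa+\nu\bigl(hg_-^{1/3}+O(\rho^{39})\bigr).
\]
Substitute this in (\ref{H0}) and (\ref{H}), and recall that $\delta_0=\sigma_-^2\rho^{39}$. We obtain
\begin{equation}\label{exp}
(\Xi_0,\Xi_+)=Y+\sigma_-^2hg_-^{1/3}\mathbf c+O(\delta_0),\qquad\Xi_-=\Gamma_-(b',a_-)+O_*(\vep).
\end{equation}

Fix $\zeta$ and $\gamma$. Say that $\tilde\gamma=(\tilde b',\tilde b,\tilde a,\tilde\kappa)$ {\it collides at $\beta$} if $|\Xi_{\tilde\gamma}-\Xi_\gamma|\le2\delta$ there.

\begin{lema}\label{few}
For given $\beta$ and $\tilde b$, at most $C$ chains collide.
\end{lema}

\begin{proof}
Differentiating (\ref{system}) gives $\pa_\kappa\Xi=\sigma_+^2\bigl((0,c_0,c_+)+o(1)\bigr)$. Compare two chains with the same $\tilde b$, and put $S=|\Delta b'|+|\Delta a|+\sigma_+^2|\Delta\kappa|$. By part (a) and (O3),
\[
\Delta\Xi=\bigl(\Delta\Gamma_-,\ c_0\sigma_+^2\Delta\kappa,\ \Delta\Gamma_++c_+\sigma_+^2\Delta\kappa\bigr)+o(S).
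\]
Here $|\Delta\Gamma_-|\asymp|\Delta b'|$ and $|\Delta\Gamma_+|\asymp|\Delta a|$ by (\ref{lip}). Thus $|\Delta\Xi|\ge cS$. The triples $(b',a,\sigma_+^2\kappa)$ are $\delta$-separated, and the lemma follows.
\end{proof}

\begin{lema}\label{short}
For given $\tilde b$, the values of $\beta$ at which some chain collides lie in an interval of length $C\delta_0/(\delta_0+|\tilde b-b|)$.
\end{lema}

\begin{proof}
Suppose that $\tilde\gamma$ collides at $\beta$. By (\ref{exp}), (\ref{bilip}) and (\ref{lip}),
\[
|\tilde a-a|+|\tilde b-b|\le C\sigma_-^2,\qquad|\tilde b'-b'|\le C_\epsilon\vep\rho^{-\epsilon}.
\]
By (O3), we may therefore make the following replacements in formula (\ref{exp}) for $\tilde\gamma$, at the cost of an error $O(\delta_0)$. We replace $\mathbf c$ and $g_-$ by their values for $\gamma$, and $h(\tilde b',\tilde b,\tilde a)$ by $h(b',\tilde b,a)$. This gives
\begin{equation}\label{coll}
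Y(\tilde b,\tilde a)-Y(b,a)=y(\beta)\,\mathbf c+O(\delta_0),
\end{equation}
where
\[
y(\beta)=\sigma_-^2\bigl(h(b',b,a)-h(b',\tilde b,a)\bigr)\,g_-(\beta)^{1/3}.
\]
The function $y$ depends only on $\gamma$ and $\tilde b$.

We may assume that $|\tilde b-b|/\delta_0$ is large. By Lemma~\ref{Y}, $|y(\beta)|\ge c|\tilde b-b|$. Since $\pa_\beta g_-=-1$ and $|g_-|\asymp1$, it follows that $|y'|\ge c|\tilde b-b|$ everywhere.

Now suppose that collisions occur at $\beta_1$ and $\beta_2$, possibly with different $\tilde a$. Subtract the two relations (\ref{coll}) and apply Lemma~\ref{Y} with $\Delta b=0$. We get $|y(\beta_1)-y(\beta_2)|\le C\delta_0$, as required.
\end{proof}

The labels $\tilde b$ are $\delta_0$-separated. Summing over them, Lemmas~\ref{few} and~\ref{short} bound the integral in (c) by $C\sum_{1\le k\le1/\delta_0}1/k\le C|\log\rho|$. This completes the proof of Proposition~\ref{key}.

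\section{Abundance of Flat Parameters}
\begin{Propo}\label{abundance}
There are constants $C_2,c_2>0$ with the following property. Let $I$ be an interval of values of $\beta$, and let $\rho$ be small in terms of $|I|$. For every small $(\bar\xi,\bar\zeta)$, the $\rho$-flat parameters fill a proportion at least $c_2$ of
\[
\Omega=\{|\xi-\bar\xi|\le C_2\rho^2\}\times\{|\zeta-\bar\zeta|\le\rho^2\}\times I .
\]
\end{Propo}

\subsection{The First Moment}
Apply Proposition~\ref{many} in each chart, at $(t_*,\bar\xi_j,\bar\zeta_j)$. Let $\alpha_i$ now denote the diagonal $3\times3$ matrix formed by the three $i$-th numbers. Take an index $i\le\rho^{-1/2}$ and a point $x\in R\,\mathbb Z^3$ with $|x-\bar\xi|\le\rho^2$. The proposition provides a cell with $\Gamma_j(b_j,a_j)=x_j$ at $\bar\zeta$, which we call the cell $(i,x)$.

Let $\gamma$ be a chain of this cell and $|\zeta-\bar\zeta|\le\rho^2$. By Proposition~\ref{key}(a) and (\ref{lip}),
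\begin{equation}\label{tube}
\pa_\zeta\Xi_\gamma=\alpha_i+O(\rho^2),\qquad\Xi_\gamma=x+\alpha_i(\zeta-\bar\zeta)+O(R).
\end{equation}
So, for $C_2$ large, the tube
\[
\cT_\gamma=\{(\xi,\zeta,\beta):\ |\zeta-\bar\zeta|\le\rho^2,\ \beta\in I,\ |\xi-\Xi_\gamma(\zeta,\beta)|\le\delta\}
\]
is contained in $\Omega$. It consists of $\rho$-flat parameters.

Let $n_{i,x}$ be the sum of the characteristic functions of the $N$ tubes of the cell. Put $n_i=\sum_xn_{i,x}$ and $n=\sum_in_i$. By (\ref{N}),
\[
\bar n:=\rho^{-1/2}N(\delta/R)^3\ge\rho^{-1/4}.
\]
Each tube has volume $\asymp\delta^3\rho^6|I|$, there are $\asymp\rho^{-3}$ points $x$, and $|\Omega|\asymp\rho^{12}|I|$. Hence
\begin{equation}\label{first}
\int n\asymp\bar n\,|\Omega| .
\end{equation}

\subsection{The Second Moment}
Let $i\ne i'$ and $\Pi=|\det(\alpha_i-\alpha_{i'})|$. Each diagonal entry of $\alpha_i-\alpha_{i'}$ has modulus at least $\rho$. Take chains $\gamma,\gamma'$ with these indices, and fix $\beta$. By (\ref{tube}), the map
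\[
\zeta\mapsto(\alpha_i-\alpha_{i'})^{-1}(\Xi_\gamma-\Xi_{\gamma'})
\]
has derivative $\mathrm{Id}+O(\rho)$ on a cube. So it is injective, with Jacobian close to one. It follows that
\[
|\cT_\gamma\cap\cT_{\gamma'}|\le C\delta^6|I|/\Pi .
\]
By (\ref{tube}) again, the tubes of the cell $(i,x)$ meet those of at most $C\Pi\rho^{-3}$ cells $(i',x')$. Therefore $\int n_in_{i'}\le C\rho^{-6}N^2\delta^6|I|$, and
\begin{equation}\label{far}
\sum_{i\ne i'}\int n_in_{i'}\le C\bar n^2|\Omega| .
\end{equation}

For a fixed $i$, (\ref{tube}) shows that the supports of the $n_{i,x}$ have bounded overlap. Proposition~\ref{key}(c) gives $\int n_{i,x}^2\le CN\delta^3\rho^6|\log\rho|$. Hence
\begin{equation}\label{near}
\sum_i\int n_i^2\le C\,\bar n\,|\Omega|\,|\log\rho|/|I| .
\end{equation}
For $\rho$ small in terms of $|I|$, this is less than $\bar n^2|\Omega|$. By (\ref{first})--(\ref{near}) and the Cauchy--Schwarz inequality,
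\[
|\{n>0\}|\ge\Bigl(\int n\Bigr)^2\Big/\int n^2\ge c_2|\Omega| .
\]
This proves Proposition~\ref{abundance}.

\section{Proof of the Main Theorem}
\subsection{From Flat Tangencies to Sinks}\label{sinks}
\begin{Propo}\label{sink}
Let $(\xi,\zeta,\beta)$ be $\rho$-flat, with function $\Phi$. There are smooth functions $\Phi_k$, converging to $\Phi$ in $C^3$ on $[t_*-T,t_*+T]$, with the following property. For large $k$ and every $t$ in this interval, the map with $\xi_0$ replaced by $\Phi_k(t)$ has a sink in $W$ of period at least $k$.
\end{Propo}

\begin{proof}
The chain is now fixed. Let $V_k$ be a transition from chart $+$ to chart $-$ that begins with $k$ letters of $a$ and ends with $k$ letters of $b'$. In (\ref{chain}), replace $s_a(w_+)$ by $A_{V_k}(w_+,w_-)$ and $u_{b'}(w_-)$ by $B_{V_k}(w_+,w_-)$. Solutions of the new system are periodic orbits in $W$ that visit each chart once per period. By Lemma~\ref{standard}, the new system converges to (\ref{chain}) in $C^\infty$.

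Put $J_{ij}=\pa E_i/\pa w_j$ and
\[
\Upsilon=J_{--}J_{00}J_{++}-J_{--}J_{0+}J_{+0}-J_{++}J_{-0}J_{0-}-J_{00}J_{+-}J_{-+}.
\]
A multiplier $\Lambda$ of the periodic orbit corresponds to a solution of the linearized equations that is multiplied by $\Lambda$ after one turn. So the determinant vanishes when $J_{+-},J_{-+}$ are replaced by $\Lambda J_{+-},\Lambda^{-1}J_{-+}$. That is,
\begin{equation}\label{mult}
\Upsilon+\Lambda\,J_{-0}J_{0+}J_{+-}+\Lambda^{-1}J_{0-}J_{+0}J_{-+}=0 .
\end{equation}

Add the equation $\Upsilon=0$ to the system, and take $(w_-,w_0,w_+,\xi_0)$ as unknowns. In the limit $k\to\infty$ we have $J_{+-}=J_{-+}=0$. Then $\Upsilon/(J_{--}J_{++})$ is the derivative of $E_0$ in $w_0$ after elimination of $w_\pm$. So the tangency of the chain is a non-degenerate solution of the limit system. By the implicit function theorem, for large $k$ there is a solution $\xi_0=\Phi_k(t)$, and $\Phi_k\to\Phi$ in $C^3$.

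At this solution, (\ref{mult}) and Lemma~\ref{standard} give, for both multipliers,
\[
|\Lambda|^2\asymp\frac{Q(V')Q(V)Q(V_k)}{P(V')P(V)P(V_k)} .
\]
This tends to zero by (\ref{diss}).
\end{proof}

We return to the parameters (\ref{pert}) and let $t_*$ vary. Call $(t_*,\xi,\zeta,\beta)$ {\it $n$-favourable} if there are $T'\in(0,1/n)$ and a smooth function $\psi$ on $[t_*-T',t_*+T']$ such that
\begin{equation}\label{fav}
|\psi^{(i)}|<(T')^{2-i}/n\qquad(0\le i\le2),
\end{equation}
and such that, for every $t$ in this interval, replacing $\xi_0$ by $\xi_0+\psi(t)$ produces a sink in $W$ of period at least $n$. This is an open condition.

By Proposition~\ref{sink}, $\rho$-flat parameters are $n$-favourable when $\rho$ is small. Fix $t_*$, and pack any cube of parameters with disjoint boxes $\Omega$. By Proposition~\ref{abundance}, the $n$-favourable parameters fill at least a proportion $c_2/2$ of the cube. By the Lebesgue density theorem they have full measure. Fubini's theorem now gives:

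\begin{Propo}\label{ae}
For almost every small $(\xi,\zeta,\beta)$, almost every $t_*$ in a fixed neighbourhood of $t_0$ is $n$-favourable for all $n$.
\end{Propo}

\subsection{Approximation of Families}
\begin{Propo}\label{dense}
Let $(f_t)$ be a $C^\infty$ family with $f_t\in\cN(W)$ on a compact interval $J$. Let $n_0\ge1$ and $\epsilon>0$. Arbitrarily close to $(f_t)$ in $\cF^\infty$, there is a $C^\infty$ family that has a sink in $W$ of period at least $n_0$ for all $t\in J$ outside a set of measure $4\epsilon$.
\end{Propo}

\begin{proof}
1. We first make most parameters active. Near any $t_0\in J$, take one chart as in Proposition~\ref{open}, and compose $f_t$ with $\vartheta_{\xi+\beta(t-t_0),0}$. For fixed $t$ and a fixed value of $\xi+\beta(t-t_0)$, there is a tangency $(b,a)$ with $a$ inner. Its speed $\pa_t\Gamma(b,a)-\beta$ vanishes for only one $\beta$. So, for almost every small $(\xi,\beta)$, almost every $t$ near $t_0$ is active.

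Choose finitely many disjoint compact intervals, each inside such a neighbourhood, that cover $J$ up to measure less than $\epsilon$. Perturb on each of them, using fixed cut-off functions in $t$ with disjoint supports and arbitrarily small $(\xi,\beta)$.

2. The active parameters of the new family form an open set. Cover it, up to measure less than $\epsilon$, by finitely many disjoint compact intervals to which Proposition~\ref{ae} applies. On each of them make the perturbation (\ref{pert}), cut off in the same way, with a typical and arbitrarily small $(\xi,\zeta,\beta)$.

3. Let $n\ge n_0$. Almost every point of these intervals is the centre of arbitrarily short intervals as in (\ref{fav}). By Vitali's theorem, finitely many disjoint ones cover all but measure $\epsilon$. Fix a smooth function $\chi$ supported in $(-1,1)$ and equal to one on $[-1+\epsilon,1-\epsilon]$. On each selected interval, add $\chi((t-t_*)/T')\psi(t)$ to $\xi_0$.

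By (\ref{fav}), the total function added has $C^2$ norm at most $C(\chi)/n$. So this perturbation is arbitrarily small in $\cF^\infty$ for large $n$. The required sink exists wherever $\chi=1$.
\end{proof}

\subsection{Genericity}
Fix $W$ and a compact interval $J$ with rational endpoints. The families in $\cF^r$ with $f_t\in\cN(W)$ for all $t\in J$ form an open set $\mathcal O_J$. Let $\mathcal S_{J,n}$ be the set of families such that
\[
\mathrm{Leb}\{t\in J:\ f_t\text{ has a sink in }W\text{ of period}\ge n\}>|J|-1/n .
\]
It is open, because sinks persist uniformly over compact sets of parameters. It is dense in $\mathcal O_J$ by Proposition~\ref{dense}.

So a generic family that belongs to $\mathcal O_J$ belongs to all $\mathcal S_{J,n}$. For such a family, the sets of parameters above decrease with $n$, and therefore all have full measure in $J$. Thus almost every $t\in J$ has sinks in $W$ of arbitrarily large period.

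Finally, it is enough to consider countably many $W$, namely the finite unions of elements of a countable basis, because the union of $K$ and the orbit of tangency is compact. The Main Theorem is proved.

\section{Homoclinic and Heteroclinic Bifurcations}
\subsection{Proof of Theorem~\ref{heteroclinic}}
Fix $m$ with $m^d+1\le m/300$. Put $L=200$, $\tau_0=Lm^2$ and $K^u=K^s=K$. Then (N1) and (N3) hold by assumption. In a short stable arc of radius $x$ centred in $K$, one half has no gap longer than $2x/\tau_0$. This gives (N2).

Take a chart at $q$ as in \ref{chart}, with $\xi=\zeta=0$. The set $\cA$ contains no small negative number. Otherwise the corresponding leaf would cross $u_0$ and create a new orbit in $W$. So the leaf $a_s$ of $p_s$ is the right endpoint of a gap of definite length, for all maps in $\cU$.

Let $b_u$ be the leaf of $p_u$. For a map in $\cU_+$ we have $\Gamma(b_u,a_s)<0$. So the point $e\in\cA_0$ corresponding to $a_s$ satisfies $e<b_u$, and $x=b_u-e$ is small. By thickness, all gaps of $\cA_0$ in $[b_u-x,b_u+x]$ have length at most $x/(2m^2)$. This interval is therefore good. Lemma~\ref{gap} gives uncountably many tangencies, and hence (N4). \hfill$\square$

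\subsection{Fat Horseshoes Near a Homoclinic Tangency}
We use the following theorem of Gonchenko, Turaev and Shilnikov \cite{GTS}; see also \cite{Kal}. Suppose that a saddle of a surface diffeomorphism has a homoclinic tangency, and let $W$ be a neighbourhood of the closure of its orbit. Then arbitrarily $C^r$-close maps have homoclinic tangencies of arbitrarily high order, with orbit in $W$. For finite $r$, a further small perturbation gives a $C^\infty$ map whose stable and unstable manifolds coincide along an arc.

\begin{Propo}\label{snake}
Let $2\le r<\infty$. Suppose that $f$ has a homoclinic tangency of a fixed saddle $p$ satisfying (\ref{saddle}), and let $W$ be a neighbourhood of the closure of its orbit. Then $f$ is in the $C^r$ closure of $\cN(W)$.
\end{Propo}

\begin{proof}
We use oscillating perturbations, as in \cite{DN}.

1. After a small perturbation, $f$ is $C^\infty$, it is linear in smooth coordinates $(x,y)$ near $p$ by Sternberg's theorem, and it has a short arc of tangency with orbit in $W$. Let $(x^+,0)=f^k(0,y^-)$ be a point of this arc. Then
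\[
f^k(x,y^-+u)=\bigl(x^++F(x,u),\ xG(x,u)\bigr),\qquad F(0,0)=0,\quad F_u\ne0,\quad G\ne0 .
\]
Compose $f$ with a map equal to $(x,y)\mapsto(x,y+h(x))$ near $(x^+,0)$, with a fixed cut-off in $y$. Here $h$ is supported in $|x-x^+|\le2\ell$, and $\ell$ is small and fixed.

Consider the points with $y=\lambda_u^{-n}(y^-+u)$, which return after $n+k$ iterates. Use the coordinates $X=x-x^+$ and $Y=F(\lambda_s^nx,u)$, on the square $|X|,|Y|\le\ell$. The return map is $(X,Y)\mapsto(Y,\bar Y)$, where
\begin{equation}\label{henon}
\phi(\bar Y)=H(Y)+B\,\Psi(X,Y,\bar Y),\qquad B=|\lambda_s\lambda_u|^n .
\end{equation}
Here $\phi$ is the inverse of $F(0,\cdot)$, and $H(Y)=\lambda_u^nh(x^++Y)-y^-$. The function $\Psi$ has derivatives bounded independently of $n$, and $|\Psi_X|\asymp1$.

2. Let $N=\lceil B^{-2\cdot10^4}\rceil$, and divide $[-\ell,\ell]$ into $N$ equal intervals. On the middle proportion $1-B$ of each, let $H$ be affine, with image the $CB$-neighbourhood of $\phi([-\ell,\ell])$, for a large constant $C$. Join these laps smoothly, keeping $H$ bounded. In one of the joining zones, let $H$ cross the value $-y^-$ from $-y^--1$ to $-y^-+1$, with slope at least one. This can be done with $\|H\|_{C^r}\le C(N/B)^r$. So, by (\ref{saddle}),
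\[
\|h\|_{C^r}\le C|\lambda_u|^{-n}B^{-(2\cdot10^4+1)r}\longrightarrow0\qquad(n\to\infty).
\]

On each lap, (\ref{henon}) gives $Y=A(X,\bar Y)$ on the whole square, with
\[
|A_{\bar Y}|\asymp1/N,\qquad|A_X|\asymp B/N .
\]
The logarithms of these two derivatives have bounded gradient. So the $N$ branches are affine-like, with distortion bounded independently of $n$. They define a horseshoe $K_n\subset W$ with the following properties, for large $n$.

-- Each return expands by $\asymp N$ and contracts by $\asymp B/N$. So $K_n$ is weakly dissipative.

-- Its dimension along stable leaves is at least $\log N/\log(CN/B)>d$.

-- Along unstable leaves, the strips have length $\asymp1/N$ and leave gaps of length $O(B/N)$, also at the ends. Any two gaps of $K_n$ are separated by a cylinder adjacent to the one of later generation. By bounded distortion, $K_n$ is $(c/B)$-thick in short unstable arcs.

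-- It is homoclinically related to $p$ inside $W$. Indeed, the graph of $h$ lies in $W^u(p)$ and crosses the square over each lap. The special joining zone makes the unstable leaves of $K_n$ cross $\{y=0\}$ transversally.

3. Take three disjoint subarcs of the arc of tangency. Perform the construction on the first, and call the horseshoe $K^u$. Its Cantor sets on stable leaves are Ahlfors regular of dimension larger than $d$. So (N2) holds with $L=200$ and some $m$. Perform the construction on the second subarc, with $n$ so large that (N3) holds for this $m$, and call the horseshoe $K^s$. This does not affect $K^u$. Both horseshoes are homoclinically related to $p$ inside $W$, so they lie in a common horseshoe $K\subset W$.

On the third subarc, create a quadratic tangency for $p$, and unfold it by a vertical translation. By the inclination lemma, unstable leaves of $K^u$ accumulate on $W^u_{\rm loc}(p)$ in $C^2$, and inner stable leaves of $K^s$ accumulate on $W^s_{\rm loc}(p)$ in $C^2$. So an arbitrarily small translation gives (N4).
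\end{proof}

\subsection{Proof of Theorem~\ref{homoclinic}}
Let $W$ be a finite union of elements of a countable basis, and let $J$ be a relatively open interval of $[0,1]$ with rational endpoints. The families with $f_t\in\cN(W)$ for some $t\in J$ form an open set $\mathcal V_{J,W}\subset\cF^r$. A generic family satisfies the Main Theorem and lies on the boundary of no $\mathcal V_{J,W}$.

Take such a family, with a tangency at $t_0$ as in the statement. Let $J$ contain $t_0$, and let $W$ contain the closure of the orbit of tangency. By Proposition~\ref{snake}, there are maps $g_k\in\cN(W)$ converging to $f_{t_0}$ in $C^r$. The families $f_t\circ f_{t_0}^{-1}\circ g_k$ belong to $\mathcal V_{J,W}$ and converge to $(f_t)$ in $\cF^r$. Hence $(f_t)$ itself belongs to $\mathcal V_{J,W}$.

So $f_t\in\cN(W)$ on an open subinterval of $J$. By the Main Theorem, almost every parameter in that subinterval has infinitely many sinks in $W$. \hfill$\square$

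\end{document}
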